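\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Ca}{\mathsf{C}}
\newcommand{\N}{\mathfrak{N}}
\newcommand{\g}{\mathfrak{g}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\V}{V}

\begin{document}
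\title[Jacquet functors and Duflo's theorem]
{Jacquet functors and Duflo's theorem \\ for filtered algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an exact and faithful Jacquet functor for Harish-Chandra
bimodules over an almost commutative algebra with an inner grading. The
only assumption is that the fixed locus of the corresponding
$\C^\times$-action has finitely many symplectic leaves. From it we obtain
Duflo's theorem for all such algebras: every prime ideal is the annihilator
of a simple highest weight module. Unlike Ginzburg's theorem \cite{Gi},
ours requires no triangular structure. It applies to quantizations of
conical symplectic singularities, to quantum Hamiltonian reductions of Weyl
algebras, and to Zhu algebras of quasi-lisse vertex algebras. Faithfulness
comes from a bound on the dimensions of attracting sets in singular Poisson
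varieties. We also extend Casselman's subrepresentation theorem to
quantized symplectic singularities with an isolated fixed point, and remove
the extra assumptions in Losev's passage \cite{L3} from category $\Oc$ to
abelian localization.
\end{abstract}
\maketitle

\section{Introduction}

Let $A$ be a filtered algebra over $\C$ with commutative, finitely
generated associated graded algebra, and let $Y$ be the corresponding
Poisson cone. Let $h\in A$ quantize the moment map of a $\C^\times$-action
$\nu$ on $Y$. (Section 2.1 has the precise conventions.)

Our aim is to carry the Jacquet functor of Casselman and Wallach
\cite{Cas,W} over to this setting, and to use it to reach all primitive
ideals of $A$ by highest weight modules.

The eigenspaces of $\ad h$ form a grading $A=\bigoplus_{n\in\Z}A_n$. The
role of the Cartan subalgebra is played by
\[
\Ca=A_0\Big/\sum_{n>0}A_{-n}A_n,
\]
and each simple $\Ca$-module $N$ is the top of a simple highest weight
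$A$-module $L(N)$. If the fixed locus $Y^\nu$ is a point, then
$\dim\Ca<\infty$ and the $L(N)$ are the simple objects of the category
$\Oc$ of \cite{BLPW}.

For a semisimple Lie algebra $\g$, Duflo \cite{Du} proved that every
primitive ideal of $U(\g)$ is the annihilator of a simple highest weight
module. Musson and Van den Bergh \cite{MVdB} found an analog for torus
reductions of Weyl algebras. The most general published version known to us
is due to Ginzburg \cite[Theorem 2.3.1]{Gi}. It requires $A$ to be finite
over a pair of opposite subalgebras, which are either commutative or
quotients of enveloping algebras of nilpotent Lie algebras. This
restriction is what makes Gabber's separation theorem applicable. We know
of no such pair for a general quantized symplectic resolution, and to our
knowledge Duflo's theorem has remained open for this class of algebras.

We settle the problem, in greater generality. Our hypothesis is
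\begin{equation}\label{F}
\text{the Poisson variety $Y^\nu$ has finitely many symplectic leaves.}
\tag{F}
\end{equation}
It holds for every $h$ if $Y$ has finitely many leaves. It also holds if
$Y^\nu$ is a point, whatever the leaves of $Y$ are. The main result is
Theorem \ref{duflo}:

\smallskip
{\em Under assumption \eqref{F}, every prime ideal of $A$ is the
annihilator of a simple highest weight module $L(N)$.}
\smallskip

Example \ref{sharp} shows that the hypothesis cannot be omitted.

The strategy is the one used by Yakimov \cite{Y} for affine Kac--Moody
algebras: extend the Jacquet functor to a new category, show that it
remains exact and faithful, and pull structural results back from category
$\Oc$. The idea of applying such a functor to $A$ itself, viewed as a
bimodule, is Ginzburg's \cite{Gi}. For a Harish-Chandra bimodule $B$ we set
\[
j(B)=\varinjlim_k\Big(B\Big/\sum_{n-m\geq k}A_mBA_n\Big)^*\subset B^*.
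\]
In section 4 we prove:

\smallskip
{\em Under assumption \eqref{F}, the functor $j$ is exact and faithful on
Harish-Chandra bimodules. If $Y^\nu$ is a point, all such bimodules have
finite length.}
\smallskip

The difficulty lies in faithfulness. In \cite{Y} it is inherited from
Casselman's theorem and in \cite{Gi} from Gabber's, and neither is
available here. We degenerate $B$ along $\nu$ and show that the
degeneration keeps the growth of $B$, provided that the attracting and
repelling sets of $\nu$ are small enough. The model for this step is the
description of Jacquet modules as nearby cycles by Emerton, Nadler, and
Vilonen \cite{ENV}, although our argument only counts dimensions. The bound
that it needs is proved in section 3:

\smallskip
{\em Let $Z\subset Y$ be a closed Poisson subvariety and assume that the
moment map vanishes on $Z^\nu$. The fixed points whose attracting set in
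$Z$ has dimension $k$ form a set of dimension at most $\dim Z-2k$.}
\smallskip

Bounds of this type are familiar for the affine Grassmannian \cite{MV} and
for symplectic resolutions \cite{BLPW}. Ours needs no resolution and no
condition on singularities. We derive it from Braden's theorem \cite{Br},
applied to the complement of the zero fiber of the moment map. This was
suggested by the compatibility of hyperbolic localization with nearby
cycles, due to Richarz \cite{Ri}.

The same method gives a subrepresentation theorem for one-sided modules
(Theorem \ref{cass}). In section 5.3 we show that an exact global section
functor on a quantized symplectic resolution with finitely many fixed
points is an equivalence as soon as it is one on category $\Oc$. Losev
\cite[Section 1.6]{L3} obtained this implication under additional
assumptions, which he verified for quiver varieties of finite and affine
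type A.

\section{Preliminaries on filtered algebras and highest weight modules}

\subsection{Filtered algebras and inner gradings}
By a {\em filtered algebra} we mean a $\C$-algebra $A$ with an exhaustive
algebra filtration $\C=F_0A\subset F_1A\subset\cdots$ and an integer
$d\geq1$, such that $R=\gr A$ is finitely generated and
\[
[F_iA,F_jA]\subset F_{i+j-d}A.
\]
Then $A$ is Noetherian, $\dim F_iA<\infty$, and $R$ is a commutative
Poisson algebra, possibly with nilpotents. The reduced variety $Y$ of $R$
is a Poisson cone with vertex $0$. Varieties may be reducible. For the
symplectic leaves of singular varieties we refer to \cite{BG}.

A filtration on an $A$-module $M$ is good if it is exhaustive and bounded
below, and $\gr M$ is finitely generated. The support $\V(M)\subset Y$ of
$\gr M$ does not depend on the good filtration. If $M\neq0$ and
$n=\dim\V(M)$, then $\dim F_iM$ lies between two positive multiples of
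$i^n$ for large $i$. The graded components of a finitely generated graded
$R$-module with support of dimension at most $n$ have dimensions
$O(i^{n-1})$. For a two-sided ideal $I$, the subvariety $\V(A/I)$ is
Poisson.

An {\em inner grading} of $A$ is given by an element $h\in F_dA$ such that
\[
A=\bigoplus_{n\in\Z}A_n,\qquad A_n=\{a\in A\mid [h,a]=na\}.
\]
Set $A_{\geq k}=\bigoplus_{n\geq k}A_n$, and similarly for the other
inequalities. All two-sided ideals and all $F_iA$ are stable under $\ad h$,
and so are graded. Hence $R=\bigoplus R_n$. If $\mu\in R_0$ is the class of
$h$ in $F_dA/F_{d-1}A$, then
\begin{equation}\label{moment}
\{\mu,f\}=nf,\qquad f\in R_n.
\end{equation}
Define the action $\nu$ on $Y$ by $f(\nu(t)y)=t^nf(y)$ for $f\in R_n$. By
\eqref{moment} it preserves all closed Poisson subvarieties.

Let $Y^+$ and $Y^-$ be the zero sets of $R_{<0}$ and $R_{>0}$. They consist
of the points $y$ for which $\nu(t)y$ has a limit as $t\to0$ and
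$t\to\infty$, respectively, and $Y^+\cap Y^-=Y^\nu$. The limit maps
$\pi^\pm\colon Y^\pm\to Y^\nu$ are characterized by $f\circ\pi^\pm=f$ for
$f\in R_0$. For a closed $\nu$-stable subvariety $Z$ we write
$Z^\pm=Z\cap Y^\pm$. The fixed locus $Y^\nu$ is the reduced variety of the
Poisson algebra
\[
\Ca^{cl}=R_0\Big/\sum_{n>0}R_{-n}R_n.
\]
This is the Poisson structure meant in \eqref{F}.

We will use the following result from Losev's appendix to \cite{ES}.

\begin{theorem}[Losev]\label{losev}
A filtered algebra whose variety has finitely many symplectic leaves has
finitely many prime ideals, and all of them are primitive.
\end{theorem}

\begin{lemma}\label{hyp}
(i) Condition \eqref{F} holds if $Y$ has finitely many leaves. It passes
from $A$ to its nonzero quotients.

(ii) If \eqref{F} holds, then $\mu$ vanishes on $Y^\nu$, and $\Ca$ has
finitely many prime ideals, all primitive.
\end{lemma}

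\begin{proof}
(i) Compare \cite[Lemma 5.4]{L2}. A leaf $\mathcal L$ of $Y$ is smooth and
$\nu$-stable, so $\mathcal L^\nu$ is smooth. At $y\in\mathcal L^\nu$ the
Hamiltonian vectors span $T_y\mathcal L$, and those of the elements of
$R_n$, $n\neq0$, have nonzero weight. Thus the Hamiltonian vectors of $R_0$
span $T_y\mathcal L^\nu$, and the components of $\mathcal L^\nu$ are leaves
of $Y^\nu$. The fixed locus of a quotient of $A$ is a closed Poisson
subvariety of $Y^\nu$, hence a union of leaves.

(ii) By \eqref{moment}, $\mu$ is constant on the leaves of $Y^\nu$, so it
takes finitely many values there. Since $Y^\nu$ is a cone and $\mu$ is
homogeneous of positive degree, the only value is $0$. For the induced
filtration, $\gr\Ca$ is a Poisson quotient of $\Ca^{cl}$, so Theorem
\ref{losev} applies to $\Ca$.
\end{proof}

If $Y^\nu=\{0\}$, then $\dim\Ca\leq\dim\Ca^{cl}<\infty$, and Theorem
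\ref{losev} is not needed.

\subsection{Highest weight modules}
The left module $\Delta=A/AA_{>0}$ is graded in degrees $\leq0$, with
$\Delta_0=\Ca$. It is also a right $\Ca$-module. Let $N$ be a simple
$\Ca$-module. The element $h$ is central in $\Ca$, so it acts on $N$ by a
scalar, by Dixmier's version of Schur's lemma. The grading of
$\Delta\otimes_\Ca N$ is therefore its decomposition into eigenspaces of
$h$, and all submodules are graded. The proper ones intersect the top
component $N$ trivially. So $\Delta\otimes_\Ca N$ has a unique simple
quotient $L(N)$, and the top component of $L(N)$ is $N$.

If a two-sided ideal $I$ does not kill $L(N)$, then $IN=L(N)$, and thus
$I\cap A_0$ does not kill $N$. This shows that
\begin{equation}\label{ann}
I\subset\Ann L(N)\iff (I\cap A_0)N=0.
\end{equation}
In particular $\Ann L(N)$ depends only on $\Ann_\Ca N$.

\subsection{Harish-Chandra bimodules}
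An $A$-bimodule $B$ is {\em Harish-Chandra} if it has an exhaustive
bimodule filtration, bounded below, such that
$[F_iA,F_jB]\subset F_{i+j-d}B$ and $\gr B$ is finitely generated over $R$.
The two actions of $R$ on $\gr B$ coincide, and we write $\V(B)\subset Y$
for its support. The class of such bimodules contains $A$ and is closed
under subquotients.

Let $I_l$ and $I_r$ be the left and right annihilators of $B$. Generators
of $B$ as a right module give an embedding of left modules
$A/I_l\hookrightarrow B^{\oplus s}$. Also $B$ is a finitely generated left
$A/I_l$-module. The same holds with the sides exchanged, so
\begin{equation}\label{lr}
\V(A/I_l)=\V(B)=\V(A/I_r).
\end{equation}

\section{Dimensions of attracting sets}

The standing assumption of this section is
\[
\mu|_{Y^\nu}=0.
\]
The two topological theorems that we use are recalled in the appendix.

\begin{proposition}\label{small}
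Let $Z\subset Y$ be a closed Poisson subvariety. For each $k\geq0$ and each
choice of sign, the set
\[
\{y\in Z^\nu\mid\dim\,(Z\cap(\pi^\pm)^{-1}(y))=k\}
\]
is empty or has dimension at most $\dim Z-2k$.
\end{proposition}

\begin{proof}
Replacing $h$ by $-h$ exchanges the signs, so we treat $\pi^+$. The case
$k=0$ is trivial. Let
\[
u\colon U=\{z\in Z\mid\mu(z)\neq0\}\hookrightarrow Z,\qquad
\G=Ru_*\Q_U.
\]
The morphism $u$ is affine. The complex $\G$ is $\nu$-equivariant because
$\mu\in R_0$. Since $\mu=\mu\circ\pi^\pm$ on $Z^\pm$, neither $Z^+$ nor
$Z^-$ meets $U$. Hence the $!$-restriction of $\G$ to $Z^-$ is zero. Take
$y\in Z^\nu$ and put $W=Z\cap(\pi^+)^{-1}(y)$. Theorem \ref{braden} and
base change give
\[
H_c^\bullet(W,\G)=0.
\]
With $W^\circ=W\setminus\{y\}$, the long exact sequence of the pair yields
\begin{equation}\label{stalk}
\mathcal H^q(\G)_y\cong H_c^{q+1}(W^\circ,\G).
\end{equation}

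We now compute $\G$ along $W^\circ$. A point $z\in W^\circ$ is not fixed by
$\nu$, so $f(z)\neq0$ for some $f\in R_n$ with $n\neq0$. Since $Z$ is
Poisson,
\[
\xi=(nf)^{-1}\{\,\cdot\,,f\}
\]
is a vector field on a neighborhood of $z$ in $Z$. By \eqref{moment},
$\xi(\mu)=1$. The flow of $\xi$ identifies an analytic neighborhood of $z$
with the product of a disc and a neighborhood of $z$ in
$Z\cap\mu^{-1}(0)$, and $\mu$ becomes the projection to the disc.
Therefore pullback along $\mu\colon U\to\C^\times$ is an isomorphism
$H^q(\C^\times,\Q)\to\mathcal H^q(\G)_z$. So the restriction of
$\mathcal H^q(\G)$ to $W^\circ$ is the constant sheaf $\Q$ for $q=0,1$, and
is zero otherwise.

If $\dim W=k\geq1$, the hypercohomology spectral sequence gives
\[
H_c^{2k+1}(W^\circ,\G)\cong H_c^{2k}(W^\circ,\Q)\neq0.
\]
By \eqref{stalk}, $y$ lies in the support of $R^{2k}u_*\Q_U$. Theorem
\ref{artin} bounds the dimension of this support by $\dim Z-2k$.
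\end{proof}

\begin{corollary}\label{fiber}
For all closed Poisson subvarieties $Z_1,Z_2\subset Y$,
\[
\dim\big(Z_1^-\times_{Y^\nu}Z_2^+\big)\leq\tfrac12(\dim Z_1+\dim Z_2).
\]
\end{corollary}

\begin{proof}
Consider the constructible set of points of $Y^\nu$ over which the fibers
of $Z_1^-$ and $Z_2^+$ have dimensions $k_1$ and $k_2$. Its dimension is at
most $\dim Z_1-2k_1$ and at most $\dim Z_2-2k_2$, hence at most the average
of these numbers. The fibers of the product over it have dimension
$k_1+k_2$.
\end{proof}

\section{Jacquet functors and nonvanishing of coinvariants}

\subsection{The Jacquet functor}
In order to treat modules and bimodules together, we work in sections 4.1
and 4.2 with an arbitrary filtered algebra $D$ and an inner grading given
by $H\in F_dD$. Put $S=\gr D$.

\begin{definition}
A $D$-module $M$ is {\em admissible} if it has a good filtration for which
$\gr M$ is finitely generated over $S_{\geq0}$.
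\end{definition}

The algebra $S_{\geq0}$ is finitely generated, so subquotients of
admissible modules are admissible. Given $M$, choose $e_s\in F_{p_s}M$,
$1\leq s\leq r$, whose symbols generate $\gr M$ over $S_{\geq0}$. Induction
on $i$ shows that
\begin{equation}\label{gen}
F_iM=\sum_s(F_{i-p_s}D\cap D_{\geq0})\,e_s,
\qquad\text{and so}\qquad D_{\geq k}M=\sum_sD_{\geq k}\,e_s
\end{equation}
for all $k\in\Z$. Note that $D_{\geq k}M=M$ for $k\leq0$.

We attach two modules to $M$:
\[
j(M)=\varinjlim_k\,(M/D_{\geq k}M)^*\subset M^*,\qquad
J(M)=\bigoplus_{k\geq0}D_{\geq k}M/D_{\geq k+1}M.
\]
Since $D_nD_{\geq k}\subset D_{\geq k+n}$, the first is a right $D$-module
and the second is a graded left $D$-module. We call $j$ the {\em Jacquet
functor}. The module $J(M)$ is generated by $J(M)_0=M/D_{>0}M$, which is
killed by $D_{<0}$. Clearly
\begin{equation}\label{nz}
J(M)\neq0\iff M\neq D_{>0}M\;\Longrightarrow\;j(M)\neq0.
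\end{equation}

\begin{proposition}\label{exact}
The contravariant functor $j$ is exact on admissible modules.
\end{proposition}

\begin{proof}
The algebra $\widetilde D=\bigoplus_{k\in\Z}D_{\geq k}t^{-k}$ is the
polynomial ring in $t$ over $\bigoplus_nD_nt^{-n}\cong D$, so it is
Noetherian. By \eqref{gen}, the $\widetilde D$-module
$\bigoplus_k(D_{\geq k}M)t^{-k}$ is finitely generated. For a submodule
$M'\subset M$, the submodule $\bigoplus_k(M'\cap D_{\geq k}M)t^{-k}$ is
then generated by finitely many homogeneous elements. Thus there is a $c$
such that
\[
M'\cap D_{\geq k+c}M\subset D_{\geq k}M'\quad\text{for all }k.
\]
A functional on $M'$ that kills $D_{\geq k}M'$ therefore extends to a
functional on $M$ that kills $D_{\geq k+c}M$. So $j(M)\to j(M')$ is
surjective. Its kernel is evidently $j(M/M')$.
\end{proof}

When the fixed point is isolated, nonvanishing implies finite length.

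\begin{proposition}\label{length}
Assume that the fixed locus in the variety of $D$ is a point. Let $M$ be an
admissible module such that $M'\neq D_{>0}M'$ for all nonzero subquotients
$M'$ of $M$. Then $M$ has finite length.
\end{proposition}

\begin{proof}
The algebra $D_0/\sum_{n>0}D_nD_{-n}$ is finite dimensional. Let $\Sigma$
be the set of eigenvalues of $H$ on it. For an admissible $M'$, the space
$J(M')_0$ is a finitely generated module over this algebra. Each $D_k$ is a
finitely generated right $D_0$-module, because $S_k$ is finitely generated
over $S_0$. So $J(M')_k=D_kJ(M')_0$ is finite dimensional, and the
eigenvalues of $H$ on it lie in $\Sigma+k$.

It follows that $H$ acts locally finitely on $j(M')$, with finite
dimensional generalized eigenspaces. Let $\ell(M')$ be the sum of their
dimensions over the eigenvalues in $\Sigma$. By Proposition \ref{exact},
$\ell$ is additive on short exact sequences. Moreover
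$\ell(M')\geq\dim M'/D_{>0}M'$, which is positive for all nonzero
subquotients of $M$. Hence the length of $M$ is at most $\ell(M)$.
\end{proof}

\subsection{Growth of Jacquet modules}
Let $M$ be admissible, with a filtration as in the definition. Denote by
$X(M)$ the common zero set, in the variety of $D$, of
\begin{equation}\label{three}
S_{<0},\qquad S_0\cap\Ann_S(\gr M),\qquad \gr(\Ann_DM).
\end{equation}
The next statement is our substitute for the theorems of Casselman and
Gabber.

\begin{proposition}\label{growth}
We have $\V(J(M))\subset X(M)$. If $M\neq0$ and $\dim X(M)\leq\dim\V(M)$,
then $J(M)\neq0$ and
\[
\dim\V(J(M))=\dim\V(M).
\]
\end{proposition}

\begin{proof}
With $e_s$ and $p_s$ as above, set
\[
M_{i,k}=\sum_s(F_{i-p_s}D\cap D_{\geq k})\,e_s,\qquad
P^i=\bigoplus_{k\in\Z}M_{i,k}/M_{i,k+1},\qquad P=\bigoplus_iP^i.
\]
By \eqref{gen}, $M_{i,k}=F_iM$ for $k\leq0$. For fixed $i$ we have
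$M_{i,k}=0$ when $k$ is large, since the spaces $F_jD$ are finite
dimensional. Therefore
\begin{equation}\label{count}
\dim P^i=\dim F_iM.
\end{equation}

The Rees algebra $D_\hbar=\bigoplus_jF_jD\,\hbar^j$ acts on $P$. For
$a\in F_jD\cap D_n$, the element $a\hbar^j$ maps the component with indices
$(i,k)$ to the one with indices $(i+j,k+n)$, through multiplication by $a$.
The module $P$ is generated by the classes $\bar e_s$ of the $e_s$ in the
components $(p_s,0)$. Since $\bigcup_iM_{i,k}=D_{\geq k}M$, the direct
limit of the maps $\hbar\colon P^i\to P^{i+1}$ is $J(M)$.

The quotient $\bar P=P/\hbar P$ is a module over the commutative algebra
$S$, generated by the images of the $\bar e_s$. We claim that the three
spaces in \eqref{three} kill these generators.
\begin{itemize}
\item The space $S_{<0}$ does, because the components of $P$ with $k<0$ are
zero.
\item Suppose that the degree $j$ symbol of $a\in F_jD\cap D_0$ kills
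$\gr M$. Then $ae_s\in F_{j+p_s-1}M=M_{j+p_s-1,0}$, so
$a\hbar^j\bar e_s\in\hbar P$.
\item The ideal $\Ann_DM$ is graded. So $\gr(\Ann_DM)$ is spanned by the
symbols of elements $a\in F_jD\cap D_n$ with $aM=0$, and these act by zero
on $P$.
\end{itemize}
Thus $\Supp\bar P\subset X(M)$.

Let $T=\bigoplus T^i\subset P$ be the $\hbar$-torsion submodule. The image
of $P^i$ in $J(M)$ is $P^i/T^i$. These images form a filtration of $J(M)$
whose associated graded module $P/(T+\hbar P)$ is a quotient of $\bar P$.
So the filtration is good, and $\V(J(M))\subset X(M)$.

Now let $n=\dim\V(M)\geq\dim X(M)$. Then $\dim\bar P^i=O(i^{n-1})$. Since
$D_\hbar$ is Noetherian, $\hbar^cT=0$ for some $c$. We have
$T\cap\hbar P=\hbar T$, so $T/\hbar T$ embeds in $\bar P$. Multiplication
by $\hbar^l$ maps $T/\hbar T$ onto $\hbar^lT/\hbar^{l+1}T$. Hence
\[
\dim T^i\leq\sum_{l=0}^{c-1}\dim\bar P^{i-l}=O(i^{n-1}).
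\]
Together with \eqref{count} this gives
\[
\dim F_iJ(M)=\dim F_iM+O(i^{n-1}).
\]
As $\dim F_iM$ grows like $i^n$, so does $\dim F_iJ(M)$.
\end{proof}

\subsection{Faithfulness on Harish-Chandra bimodules}
We return to the algebra $A$ and take
\[
D=A\otimes A^{op},\qquad H=-(h\otimes1+1\otimes h).
\]
Then $A_m\otimes A_n\subset D_{n-m}$, and
\[
D_{>0}B=A_{<0}B+BA_{>0}
\]
for every bimodule $B$. The algebra $S=R\otimes R$ acts on the associated
graded module of a Harish-Chandra bimodule through the multiplication map
$S\to R$. This map is already surjective on $S_{\geq0}$, which contains
$R_{\leq0}\otimes1$ and $1\otimes R_{\geq0}$. Hence Harish-Chandra
bimodules are admissible.

\begin{theorem}\label{faithful}
Assume \eqref{F}, and let $B$ be a nonzero Harish-Chandra bimodule with
$Z=\V(B)$.

(i) We have $\V(J(B))\subset Z^-\times_{Y^\nu}Z^+$ and
$\dim\V(J(B))=\dim Z$. In particular
\[
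B\neq A_{<0}B+BA_{>0}.
\]

(ii) The functor $j$ is exact and faithful on Harish-Chandra bimodules, and
$\bigcap_kD_{\geq k}B=0$.

(iii) If $Y^\nu=\{0\}$, then $B$ has finite length.
\end{theorem}

\begin{proof}
(i) We go through the equations \eqref{three}. The space $S_{<0}$ contains
$R_{>0}\otimes1$ and $1\otimes R_{<0}$, so $X(B)\subset Y^-\times Y^+$. For
$f\in R_0$, the element $f\otimes1-1\otimes f\in S_0$ kills $\gr B$. So
$\pi^-(y_1)=\pi^+(y_2)$ for all $(y_1,y_2)\in X(B)$. Finally
$X(B)\subset Z\times Z$ by \eqref{lr}. Thus
\[
X(B)\subset Z^-\times_{Y^\nu}Z^+.
\]
The subvariety $Z$ is Poisson by \eqref{lr}. Lemma \ref{hyp}(ii) and
Corollary \ref{fiber} give $\dim X(B)\leq\dim Z$. The variety of $B$ as a
$D$-module is the diagonal copy of $Z$, so Proposition \ref{growth}
applies.

(ii) The functor is exact by Proposition \ref{exact}. It kills no nonzero
object by (i) and \eqref{nz}, so it is faithful. For the subbimodule
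$B'=\bigcap_kD_{\geq k}B$, the restriction map $j(B)\to j(B')$ is both zero
and surjective. Hence $B'=0$.

(iii) The fixed locus for $D$ is $Y^\nu\times Y^\nu$. Apply (i) and
Proposition \ref{length}.
\end{proof}

\subsection{A subrepresentation theorem}
For one-sided modules we need the Bernstein inequality in the following
form \cite[Theorem 1.1(1)]{L1}. Suppose that $Y$ has finitely many leaves
and that their algebraic fundamental groups are finite. Then
\begin{equation}\label{bern}
2\dim\V(M)\geq\dim\V(A/\Ann M)
\end{equation}
for every simple $A$-module $M$. These hypotheses hold if $Y$ has
symplectic singularities, by results of Kaledin \cite{Ka} and Namikawa
\cite{Na}; see \cite[Section 1.4]{L1}.

\begin{theorem}\label{cass}
Assume that $Y$ has finitely many leaves, all with finite algebraic
fundamental group, and that $Y^\nu=\{0\}$. Let $M$ be a nonzero finitely
generated $A$-module with $\V(M)\cap Y^+=\{0\}$. Then $M\neq A_{<0}M$ and
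$M$ has finite length. If $M$ is simple, it embeds in the coinduced module
\[
\Hom_{A_{\leq0}}(A,N)
\]
for some simple $\Ca$-module $N$, on which $A_{<0}$ acts by zero.
\end{theorem}

\begin{proof}
Take $D=A$ and $H=-h$, so that $D_{>0}=A_{<0}$. The quotient
$\gr M/R_{<0}\gr M$ is supported at $0$, hence finite dimensional. By the
graded Nakayama lemma, $M$ is admissible.

Suppose first that $M$ is simple, and let $Z=\V(A/\Ann M)$. Then
$X(M)\subset Z^-$. Proposition \ref{small} and \eqref{bern} give
\[
\dim Z^-\leq\tfrac12\dim Z\leq\dim\V(M).
\]
So $M\neq A_{<0}M$ by Proposition \ref{growth}. The finite dimensional
$\Ca$-module $M/A_{<0}M$ has a simple quotient $N$. Frobenius reciprocity
gives a nonzero map $M\to\Hom_{A_{\leq0}}(A,N)$, which is injective.

In general, each nonzero subquotient $M'$ of $M$ satisfies the hypothesis
and has a simple quotient. Thus $M'\neq A_{<0}M'$, and Proposition
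\ref{length} completes the proof.
\end{proof}

The theorem covers the analogs of Harish-Chandra modules for real forms.
Let $\tau$ be an involution of $Y$ with $\tau\nu(t)=\nu(t)^{-1}\tau$. Then
$Y^\tau\cap Y^+\subset Y^+\cap Y^-=\{0\}$, so it applies whenever
$\V(M)\subset Y^\tau$. For a central reduction of $U(\g)$ and a split real
form, this is Casselman's subrepresentation theorem in its algebraic form.

\section{Structure of the primitive spectrum}

\subsection{Main result}

\begin{theorem}\label{duflo}
Let $A$ be a filtered algebra with an inner grading, and assume that
$Y^\nu$ has finitely many symplectic leaves. Then every prime ideal of $A$
is the annihilator of $L(N)$ for some simple $\Ca$-module $N$.
\end{theorem}

We will deduce this from Theorem \ref{faithful} and the following lemma,
whose proof comes afterwards.

\begin{lemma}\label{nil}
Assume \eqref{F}, and let $K$ be the intersection of the annihilators of
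all the modules $L(N)$. Then $K^m\Delta=0$ for some $m\geq1$.
\end{lemma}

\noindent
{\em Proof of Theorem \ref{duflo}.}
Let $I$ be a prime ideal. The algebra $A/I$ satisfies \eqref{F} by Lemma
\ref{hyp}(i), and its simple highest weight modules are simple highest
weight modules for $A$. So we may assume that $A$ is prime and $I=0$.

The bimodule $J(A)$ is generated by the class $v\in J(A)_0$ of $1$. Left
multiplication by $A_{>0}$ lowers the degree, so $A_{>0}v=0$ and $Av$ is a
quotient of $\Delta$. By Lemma \ref{nil},
\[
K^mJ(A)=K^mAvA=0.
\]
Put $Z_1=\V(A/K^m)$. Theorem \ref{faithful}(i) now gives
\[
\V(J(A))\subset Z_1^-\times_{Y^\nu}Y^+,\qquad \dim\V(J(A))=\dim Y.
\]
Corollary \ref{fiber} then forces $\dim Z_1=\dim Y$.

A nonzero ideal of a prime Noetherian algebra contains a regular element,
so the quotient by it has smaller Gelfand--Kirillov dimension
\cite[Korollar 3.6]{BK}. Therefore $K^m=0$, and $K=0$ because $A$ is prime.
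By \eqref{ann} and Lemma \ref{hyp}(ii), there are only finitely many ideals
$\Ann L(N)$. Their product lies in $K=0$, so one of them is zero.
\qed

\medskip
\noindent
{\em Proof of Lemma \ref{nil}.}
We may assume that $\Delta\neq0$. Let $\N$ be the intersection of the
primitive ideals of $\Ca$. By Lemma \ref{hyp}(ii) it is the prime radical
of the Noetherian algebra $\Ca$, so $\N^r=0$ for some $r$. The image of
$K\cap A_0$ in $\Ca$ lies in $\N$, by \eqref{ann}.

The scalars by which $h$ acts on the simple $\Ca$-modules form a finite set
$\Sigma$. The polynomial $q(x)=\prod_{\sigma\in\Sigma}(x-\sigma)^r$
satisfies $q(h)=0$ in $\Ca$. Consequently $q(h-n)$ kills $\Delta_n$.

Let $\mathcal E_n$ be the class of graded subquotients of $\Delta$ that
vanish in degrees greater than $n$. If $M\in\mathcal E_n$, then $M_n$ is a
$\Ca$-module, and it is killed by both $q(h)$ and $q(h-n)$. So $M_n=0$
unless $n\in\Sigma-\Sigma$. Hence $\mathcal E_n$ contains only the zero
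module when $n\ll0$. Since $\Delta\in\mathcal E_0$, it suffices to prove
that if $K^m$ kills $\mathcal E_{n-1}$, then some power of $K$ kills
$\mathcal E_n$.

Given $M\in\mathcal E_n$, set $M^{(s)}=A\,\N^sM_n$ for $0\leq s\leq r$.
Then $M^{(r)}=0$ and $M/M^{(0)}\in\mathcal E_{n-1}$. Each quotient
$Q=M^{(s)}/M^{(s+1)}$ is generated by
\[
Q_n=\N^sM_n/\N^{s+1}M_n.
\]
So $KQ=KQ_n$, and its component of degree $n$ is $(K\cap A_0)Q_n=0$. Thus
$KQ\in\mathcal E_{n-1}$ and $K^{m+1}Q=0$. Altogether $K^{m+r(m+1)}M=0$.
\qed

\begin{corollary}\label{finite}
Under assumption \eqref{F}, the rule $\Ann_\Ca N\mapsto\Ann L(N)$ maps the
primitive ideals of $\Ca$ onto the prime ideals of $A$. In particular $A$
has finitely many prime ideals, and all are primitive. If $Y^\nu=\{0\}$,
their number is at most $\dim\Ca^{cl}$.
\end{corollary}

We do not describe the fibers of this map.

\begin{example}\label{sharp}
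Let $A$ be generated by $x^{\pm1}$ and $h$, with $[h,x]=x$ and with all
three generators in $F_1A$. Here $d=1$ and $R=\C[x,y,\mu]/(xy)$. The fixed
locus is a line with zero bracket, so \eqref{F} fails. Since $x$ is
invertible, $\Ca=0$ and $A$ has no highest weight modules. Thus the
conclusions of Theorems \ref{faithful} and \ref{duflo} both fail.
\end{example}

\subsection{Classes of examples}
By Lemma \ref{hyp}(i), Theorem \ref{duflo} holds for every inner grading on
each of the following algebras.

(a) Filtered quantizations of conical symplectic singularities. Their
varieties have finitely many leaves by \cite[Theorem 2.3]{Ka}. No
resolution is required, and $\nu$ need not have isolated fixed points.

(b) Nonzero quantum Hamiltonian reductions of the Weyl algebra of a
symplectic vector space $E$ by a reductive group $G\subset\mathrm{Sp}(E)$.
Their varieties have finitely many leaves by \cite[Section 2.3]{L1}. Every
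one-parameter subgroup of $\mathrm{Sp}(E)$ that commutes with $G$ gives an
inner grading. This includes the quantized Nakajima quiver varieties for
all quivers, dimension vectors, and parameters, with no flatness assumption
on the moment map.

(c) The Zhu algebra \cite{Zhu} of a finitely strongly generated vertex
operator algebra $\mathcal V$ of CFT type which is quasi-lisse in the sense
of \cite{AK}. The associated graded of the Zhu algebra is a Poisson
quotient of the $C_2$-algebra of $\mathcal V$ (see \cite{ALY}), and so has
finitely many leaves. A vector of conformal weight one whose zero mode is
diagonalizable with integer eigenvalues gives an inner grading. So for each
simple positive energy $\mathcal V$-module there is another one, whose top
is a highest weight module with the same annihilator. In particular the two
have the same lowest conformal weight.

\subsection{Localization and category $\Oc$}
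We follow the notation of \cite[Section 1]{L3}. Let $X\to Y$ be a conical
symplectic resolution with a Hamiltonian torus action that commutes with
the dilations and has finitely many fixed points. Let $\nu$ be a generic
one-parameter subgroup. Denote by $\mathcal A_\lambda^\theta$ the
quantization of $X$ with parameter $\lambda$, and by $\mathcal A_\lambda$
its algebra of global sections. The action $\nu$ lifts to an inner grading
of $\mathcal A_\lambda$. One has the categories
$\Oc_\nu(\mathcal A^\theta_\lambda)$ and $\Oc_\nu(\mathcal A_\lambda)$, see
\cite[Section 3]{BLPW}.

\begin{corollary}\label{loc}
Assume that
$\Gamma\colon\Coh(\mathcal A_\lambda^\theta)\to\mathcal A_\lambda\text{-}
\mathrm{mod}$ is exact. Then $\Gamma$ is an equivalence if and only if it
kills no nonzero object of $\Oc_\nu(\mathcal A_\lambda^\theta)$.
\end{corollary}

\begin{proof}
Only the ``if'' part needs proof. Choose $\lambda'=\lambda+\chi$, with
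$\chi$ the class of a sufficiently high power of an ample line bundle.
Translation by $\chi$, followed by global sections, identifies
$\Coh(\mathcal A_\lambda^\theta)$ with
$\mathcal A_{\lambda'}\text{-}\mathrm{mod}$; see \cite[Section 5]{BPW} and
\cite[Section 2.2]{L1}. It matches the categories $\Oc$ \cite{BLPW}.

Let $Q$ be the module corresponding to $\mathcal A_\lambda^\theta$. Then
$\Gamma$ becomes $\Hom(Q,\cdot\,)$, and $\End(Q)^{op}=\mathcal A_\lambda$.
Since $\Gamma$ is exact, $Q$ is projective. Its trace ideal $I$ satisfies
$IQ=Q$. If $I$ were proper, Theorem \ref{duflo}, applied to a maximal ideal
containing $I$, would give a simple module
$L\in\Oc_\nu(\mathcal A_{\lambda'})$ with $IL=0$. Then $\Hom(Q,L)=0$,
contrary to the assumption. So $Q$ is a progenerator, and $\Gamma$ is an
equivalence.
\end{proof}

Losev calls $\lambda$ {\em $\Oc$-regular} if $\Ca$ is commutative and
semisimple, of dimension equal to the number of fixed points in $X$. He
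shows in \cite[Section 1.6]{L3} that an exact $\Gamma$ is then an
equivalence between the categories $\Oc$. By Corollary \ref{loc}, exactness
and $\Oc$-regularity imply abelian localization for every $X$ as above.

\section{Appendix: Hyperbolic localization and affine morphisms}

Here we state the two results used in section 3. Sheaves are sheaves of
$\Q$-vector spaces in the classical topology, with algebraically
constructible cohomology.

Let $Z$ be an affine variety with a $\C^\times$-action $\nu$. Denote by
$g^\pm\colon Z^\pm\hookrightarrow Z$ the inclusions of the attracting and
repelling sets, and by $\pi^\pm\colon Z^\pm\to Z^\nu$ the limit maps.

\begin{theorem}[Braden {\cite[Theorem 1]{Br}}]\label{braden}
For every $\nu$-equivariant bounded constructible complex $\G$ on $Z$,
\[
R\pi^+_!(g^+)^*\G\cong R\pi^-_*(g^-)^!\G.
\]
\end{theorem}

In \cite{Br} the variety is normal. The statement above follows by pushing
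$\G$ forward along an equivariant closed embedding of $Z$ into a vector
space and using base change.

\begin{theorem}[Artin; see {\cite[Th\'eor\`eme 4.1.1]{BBD}}]\label{artin}
If $u\colon U\to Z$ is an affine morphism of varieties, then the support of
$R^qu_*\Q_U$ is empty or has dimension at most $\dim U-q$.
\end{theorem}

This is the right exactness of $Ru_*$ for the perverse $t$-structure,
applied to the complex $\Q_U[\dim U]$, which lies in ${}^pD^{\leq0}$ for
every variety $U$.

\end{document}
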